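# A deterministic approximation scheme for network unreliability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that approximates, to relative error $\varepsilon$, the probability that a graph disconnects under independent edge failures. It works for every graph and all failure probabilities. Its running time is polynomial in the input size, with an exponent independent of $\varepsilon$, and quasi-polynomial in $1/\varepsilon$. Since Karger's randomized scheme of 1995, a deterministic scheme had been known only for highly reliable networks. We also show that the expected number of failed cuts is within a constant factor of the disconnection probability whenever that probability is at most $1/2$.

## 1. Introduction

Let $G$ be an undirected multigraph on $n\ge2$ vertices whose edges fail independently with probabilities $p_e$. Let $U$ be the probability that $G$ disconnects, and let $R=1-U$. Computing $U$ exactly is #P-hard [PB83].

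**Previous algorithms.** Karger [Kar99] gave the first fully polynomial randomized approximation scheme for $U$. Its running time was reduced to $n^{3+o(1)}\varepsilon^{-2}$ by Harris and Srinivasan [HS18], to near-quadratic by Karger [Kar20], and to almost linear by Cen, Li and Panigrahi [CLP25]. Approximation schemes are also known for hypergraph unreliability [Zhe26], for $R$ [GJ19], and for two-terminal reliability [FFG26]. All of these are randomized.

Karger [Kar99] also gave a deterministic scheme in the regime where a minimum cut fails with probability at most $n^{-2-\Omega(1)}$. There a union bound shows that only near-minimum cuts matter. For less reliable networks his algorithm uses Monte Carlo simulation. To my knowledge, no deterministic polynomial-time scheme was known for general inputs, even for fixed $\varepsilon$ and $p_e=1/2$.

**Theorem 1.** Let the input, of $s$ bits, consist of $G$, rational probabilities $p_e$, and $\varepsilon\in(0,1/2]$.

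(a) A deterministic algorithm outputs $\hat U$ with $|\hat U-U|\le\varepsilon U$ in time
$$s^{O(1)}\exp\big(O(\log^3(1/\varepsilon)\,\log^{0.99}(n/\varepsilon))\big)\;\le\; s^{O(1)}\exp\big(O(\log^{300}(1/\varepsilon))\big).$$

(b) For every fixed $\beta>0$, deterministic time $(s/\varepsilon)^{O_\beta(1)}$ suffices on inputs with $U\le n^{-\beta}$.

Part (a) is an efficient polynomial-time approximation scheme for all inputs. Whether the dependence on $1/\varepsilon$ can be made polynomial for all inputs remains open.

**Previous structural results.** The central parameter in [HS18] is the expected number $\bar Z$ of failed cuts. Harris and Srinivasan proved $\bar Z=O(U)$ when a minimum cut fails with probability at most $n^{-2-\Omega(1)}$. Karger's phase transition [Kar20], in the form of [CHLP24, Lemma 2.1], gives $\bar Z=(1+o(1))U$ below a threshold at which $U=n^{-O(1/\log\log n)}$. The following bound needs no smallness assumption.

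**Theorem 2.** Let $K+1$ be the number of components after the failures. For each $q\ge1$ there is a constant $C_q$ such that $\mathbb E\,q^K\le R^{-C_q}$ for every graph and all $p_e$. In particular,
$$U\le\bar Z\le(1-U)^{-C_2}-1,$$
so $\bar Z=O(U)$ whenever $U\le1/2$.

**Outline.** A differential inequality in the spirit of [HS18] shows that no connectivity threshold has relative width smaller than order $1/\log^2n$. Section 3 improves the exponent from $2$ to $1.97$. Section 4 deduces tail bounds for $K$. Sections 5 and 6 then truncate the inclusion–exclusion formula for $R$ to partitions that, for fixed $\varepsilon$, cut only $k=O(\log^{0.985}n)$ edges of a tree in a fixed packing. Section 7 sums over these partitions exactly in time $\mathrm{poly}(n)(\log n)^{O(k)}$. This is polynomial because the exponent is below $2$.

## 2. Preliminaries

We write $C$ for absolute constants, which may change between occurrences. Algorithms are described with real arithmetic; polynomially many bits of precision suffice throughout.

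Contract edges with $p_e=0$ and put $w_e=\ln(1/p_e)$. Weights of parallel edges add. The union of independent samples with weights $v$ and $v'$ is a sample with weights $v+v'$.

Let $\|w\|$ be the total weight. For $S\subseteq V$, let $w(S)$ be the weight of the edges leaving $S$. For a partition $\pi$, let $w(\pi)=\frac12\sum_{B\in\pi}w(B)$ be the weight between its parts. Let $\Pi$ be the random partition into components, so that $K=|\Pi|-1$. Put
$$\kappa=\kappa(w)=\mathbb E|\Pi|,\qquad d(e)=\mathbb P(\text{the ends of $e$ lie in different components}).$$

Conditioning on the state of $e$ gives, for any function $g$,
$$\frac{\partial}{\partial w_e}\mathbb E_G\,g(|\Pi|)=\mathbb E_{G/e}\,g(|\Pi|)-\mathbb E_G\,g(|\Pi|).\tag{1}$$
Also $\kappa(G/e)=\kappa-d(e)$. So the derivatives of $\kappa$ and $R$ in a direction $v$ are $-\mathbb E\,v(\Pi)$ and $\mathbb E[v(\Pi)\mathbf 1_{K=1}]$, respectively.

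A nonempty set whose boundary fails contains a component. Hence, for disjoint nonempty sets $B_i$, and by Jensen's inequality for any partition $\pi$,
$$\sum_ie^{-w(B_i)}\le\kappa,\qquad|\pi|\le\kappa\,e^{2w(\pi)/|\pi|}.\tag{2}$$

Let $G^{(m)}$ consist of $m$ copies of $G$ glued at one vertex. Its reliability is $R^m$, and its value of $K$ is a sum of $m$ independent copies of $K$.

We use three known results.

**(A) Small cuts** [Kar99, VY92]. If the minimum cut has weight $\lambda>0$, then for each integer $j\ge1$ at most $n^{2j}$ cuts have weight at most $j\lambda$. Cuts can be listed in increasing order of weight with deterministic polynomial delay.

**(B) Tree packing** [NW61, Tut61]. If $w(\pi)\ge\sigma(|\pi|-1)$ for every partition $\pi$, there is a random spanning tree containing each edge $e$ with probability at most $w_e/\sigma$. An $M$-edge-connected multigraph has $\lfloor M/2\rfloor$ edge-disjoint spanning trees, which matroid partition finds in deterministic polynomial time.

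**(C) Räcke decomposition** [Räc02, BKR03, HHR03]. Let a connected graph have integer weights $w$. In deterministic time $\mathrm{poly}(n,\|w\|)$ one can compute a laminar family of *pieces*, of depth $h=O(\log n)$ and containing $V$ and all singletons, with the following property for some $\alpha=(\log n)^{O(1)}$. For each $S\subseteq V$, the indicator of $S$ on singletons extends to a $0/1$ labelling of all pieces such that
$$\sum\{w(P):P\text{ is labelled differently from its parent}\}\le\alpha\,w(S).$$

The cited theorem says that every flow feasible in the tree with capacities $w(P)$ can be routed in $G$ with congestion $\alpha$. The form above follows by max-flow min-cut in the tree. The construction uses multicommodity flows and approximate sparsest cuts, both of which have deterministic polynomial-time algorithms [LLR95].

## 3. The width of the connectivity threshold

In Sections 3 and 4 the graph need not be connected.

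**Lemma 3.** If $0\le v\le w$ and $0\le\delta\le1$, then
$$\ln\frac{\kappa(w-\delta v)}{\kappa}\le\sqrt\delta\,\ln\frac{\kappa(w-v)}{\kappa}.$$

*Proof.* Let $\Pi_\delta$ be the component partition under the weights $w-\delta v$. Put $\kappa_\delta=\mathbb E|\Pi_\delta|$ and $y(\delta)=\ln(\kappa_\delta/\kappa)$. When an independent sample of weight $\delta v$ is added, a component $B$ of $\Pi_\delta$ remains a component with probability $e^{-\delta v(B)}$. Together with (1), this gives
$$\frac1{\kappa_\delta}\mathbb E\sum_{B\in\Pi_\delta}e^{-\delta v(B)}\le e^{-y},\qquad\frac1{\kappa_\delta}\mathbb E\sum_{B\in\Pi_\delta}v(B)=2y'.\tag{3}$$
Jensen's inequality yields $y\le2\delta y'$. So $y/\sqrt\delta$ is nondecreasing. ∎

**Theorem 4.** Let $\delta_*=(\ln(en/\kappa))^{-1.97}$. Then
$$\kappa((1-\delta_*)w)\le C\kappa\qquad\text{and}\qquad\mathbb E\,w(\Pi)\le C\kappa\,(\ln(en/\kappa))^{1.97}.$$

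*Proof.* Use the notation of Lemma 3 with $v=w$.

**Claim.** If $\delta\le1/1.4$, $y=y(\delta)\ge1000$ and $\delta y'(\delta)\le0.51y$, then $y(1.4\delta)\ge1.19y$.

Assume the claim and suppose $y(\delta_*)\ge1000$. Let $\delta$ maximize $y(\delta)/\delta^{0.51}$ on $[\delta_*,1]$. If $\delta\le1/1.4$, the claim applies and contradicts maximality, because $1.4^{0.51}<1.19$. So $\delta>1/1.4$. Since $y(1)=\ln(n/\kappa)$ and $0.51\cdot1.97>1$,
$$y(\delta_*)\le1.19\,\delta_*^{0.51}\ln(n/\kappa)\le1.19,$$
a contradiction. This proves the first assertion.

The derivative $\kappa_\delta'=\mathbb E\,w(\Pi_\delta)$ is nondecreasing in $\delta$. Hence $\mathbb E\,w(\Pi)\le\kappa_{\delta_*}/\delta_*$, which gives the second assertion.

It remains to prove the claim. As in Karger's cut-counting bound [Kar00], the gain comes from the fact that a tree crosses a cut an integer number of times.

*Many components have nearly the same boundary weight.* Under the probability measure on components used in (3), put $X=\delta w(B)-y$. Then $\mathbb Ee^{-X}\le1$ and $\mathbb EX\le0.02y$. It follows that $\mathbb P(X<-2)\le e^{-2}$ and $\mathbb E\max(X,0)\le0.02y+1$. The latter gives $\mathbb P(X>0.05y)\le1/2$. Call a set $B$ *typical* if
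$$y-2\le\delta w(B)\le1.05y.$$
The expected number of typical components of $\Pi_\delta$ is at least $\kappa_\delta/3$.

*A random forest.* Put $\delta_0=1.4\delta$ and $\sigma=0.99y/(2\delta_0)$. Typical sets satisfy $w(B)\le2.97\sigma$.

Condition on the contracted graph $H=G/\Pi_{\delta_0}$, which has $n_H$ vertices. The partition $\Pi_\delta$ is obtained by sampling $H$ with weights $0.4\delta w$. Let $\kappa_H$ be the expected number of components of $H$ with weights $\delta_0w$. Then $\mathbb E\kappa_H=\kappa$ and $\mathbb En_H=\kappa_{\delta_0}$.

Choose a partition $\mathcal P$ of $V(H)$ maximizing $|\mathcal P|-w(\mathcal P)/\sigma$. Comparison with the one-part partition gives $w(\mathcal P)\le\sigma|\mathcal P|$. So $|\mathcal P|\le\kappa_He^{0.99y}$ by (2).

By maximality, each part satisfies the hypothesis of (B). Choose a random spanning tree in each part, independently of $\Pi_\delta$ given $H$, and root each tree. The resulting forest crosses a typical set at most $2.97$ times in expectation. It therefore crosses that set at most twice with probability at least $0.01$.

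*Counting typical components crossed at most twice.* Fix the forest and put $r=e^{0.2(y-2)}$. By a *subtree* we mean a vertex together with all its descendants. Discard the components that

- contain a root (at most $\kappa_He^{0.99y}$ of them);
- contain a subtree $T$ with $w(T)<2\sigma$ (at most $\kappa_He^{0.99y}$, by (2)); or
- contain more than $r$ vertices of $H$ (at most $n_H/r$).

A remaining typical component $B$ that is crossed at most twice has one of three forms, where $T_1,T_2$ are subtrees.

1. $B=T_1$. There are $n_H$ candidates.
2. $B=T_1\setminus T_2$ with $T_2\subset T_1$. Given $T_2$, there are at most $r$ choices of $T_1$.
3. $B=T_1\sqcup T_2$ with $w(T_1),w(T_2)\ge2\sigma$. The weight between $T_1$ and $T_2$ is $\frac12(w(T_1)+w(T_2)-w(B))\ge w(T_1)/4$. Given $T_1$, the possible $T_2$ therefore lie on at most four chains of nested subtrees (compare [MN20]). This leaves at most $4r$ choices.

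So there are at most $6n_Hr$ typical candidates, determined by $H$ and the forest. Each is a component with probability at most $e^{-0.4(y-2)}=r^{-2}$. Taking expectations,
$$\frac{\kappa e^y}{300}\le2\kappa e^{0.99y}+\frac{7\kappa_{\delta_0}}r.$$
For $y\ge1000$, the first term on the right is at most half the left side. Therefore
$$y(\delta_0)\ge1.2y-0.4-\ln4200\ge1.19y.\qquad∎$$

## 4. The number of components

**Lemma 5.** There is a constant $C_1\ge1$ such that, if $w\ne0$, some edge of positive weight satisfies $d(e)\le\Delta(\kappa/n)$, where
$$\Delta(x)=C_1\,x\,(\ln(e/x))^{0.97}.$$

*Proof.* If $\kappa/n\ge1/e$, use $d(e)\le1$. Otherwise apply (2) to the partition into singletons, which gives $\|w\|\ge\frac n2\ln(n/\kappa)$. Theorem 4 bounds $\sum_ew_ed(e)=\mathbb E\,w(\Pi)$. Divide the two bounds. ∎

Thus there is always an edge whose contraction changes $\kappa$ very little. The next lemma turns this into moment bounds.

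**Lemma 6.** Let $\varphi$ be concave and continuously differentiable on $[0,1]$. Put $u(x)=\Delta(x)|\varphi'(x)|$ and $b(x)=\varphi(x)-x\varphi'(x)$. If $u\le1/2$ and $b\ge u^2$ on $(0,1]$, then every weighted graph satisfies
$$\mathbb E\,e^{\varphi(1)|\Pi|}\le e^{n\varphi(\kappa/n)}.$$

*Proof.* Write $f(G)$ for the left side and $\Phi(n,\kappa)$ for the right side. They are equal when all weights are zero, and in particular when $n=1$. We use induction on $n$.

Maximize $f-\Phi$ over the compact set of weight vectors between $0$ and $w$. It suffices to show $f\le\Phi$ at a maximizer, which we may assume is nonzero. At this maximizer take the edge $e$ of Lemma 5. Put $x=\kappa/n$ and $z=d(e)\varphi'(x)$, so that $|z|\le u(x)$.

The weight of $e$ may be decreased, so the derivative of $f-\Phi$ with respect to it is nonnegative. By (1),
$$f(G)\le f(G/e)+z\,\Phi(n,\kappa).$$

The function $(n,\kappa)\mapsto n\varphi(\kappa/n)$ is concave, with partial derivatives $b(x)$ and $\varphi'(x)$. So by induction,
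$$f(G/e)\le\Phi(n-1,\kappa-d(e))\le e^{-b(x)-z}\,\Phi(n,\kappa)\le(1-z)\,\Phi(n,\kappa).$$
The last step uses $e^{-z-z^2}\le1-z$ for $|z|\le1/2$. The two displays give $f(G)\le\Phi(n,\kappa)$. ∎

**Theorem 7.** Every weighted graph satisfies:

(i) $\kappa\le2+C\ln(1/R)$;

(ii) $\mathbb E\,e^{t|\Pi|}\le\exp\big(\kappa\,e^{Ct^{67}}\big)$ for all $t\ge1$.

*Proof.* For $0<\gamma\le1$ we have $\ln(e/x)\le(4/\gamma)x^{-\gamma/4}$. Hence
$$\Delta(x)\le Dx^{1-\gamma/4},\qquad D=4C_1\gamma^{-0.97}.$$

(i) Take $\gamma=1$, $a=1/(13D^2)$ and $\varphi(x)=-a(x+x^{3/2})$. Then $u\le2.5aDx^{3/4}$ and $b=ax^{3/2}/2$, so Lemma 6 applies. It gives $Re^{-2a}\le e^{-a\kappa}$.

(ii) Choose $\gamma=(32C_1t)^{-100/3}\le1/2$, so that $B:=1/(4D\gamma)$ equals $2t$. Define $x_0$ by $x_0^\gamma=\gamma^2$. Let $\varphi(0)=0$ and
$$\varphi'(x)=\begin{cases}B\gamma\,x_0^{\gamma-1}\big(2-\sqrt{x/x_0}\big),&x\le x_0,\\ B\gamma\,x^{\gamma-1},&x\ge x_0.\end{cases}$$
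This derivative is continuous and decreasing.

For $x\le x_0$, put $\rho=x/x_0$. Then
$$u\le\tfrac12\gamma^{3/2}\rho^{3/4},\qquad b=\tfrac13B\gamma^3\rho^{3/2}\ge u^2.$$
For $x\ge x_0$, put $\xi=x^\gamma$. Then
$$u\le\tfrac14\xi^{3/4},\qquad b=B(1-\gamma)(\xi-\gamma^2)+\tfrac13B\gamma^3.$$
The first term of $b$ is at least $u^2$ when $\xi\ge2\gamma^2$. The second is at least $u^2$ when $\xi\le2\gamma^2$.

So Lemma 6 applies. Finally, $\varphi(1)\ge B(1-\gamma^2)\ge t$, and $n\varphi(\kappa/n)\le\kappa\varphi'(0)$, where
$$\varphi'(0)\le1/x_0\le e^{2/\gamma^2}\le e^{Ct^{67}}.\qquad∎$$

**Proof of Theorem 2.** By Theorem 7, there is a constant $C_q$ with $\ln\mathbb E\,q^K\le C_q(1+\ln(1/R))$ for every graph. Apply this to $G^{(m)}$, divide by $m$, and let $m\to\infty$. The bounds on $\bar Z$ follow because exactly $2^K-1$ cuts fail. ∎

**Corollary 8.** If $0\le v\le w$, then $\mathbb E\,e^{v(\Pi)/2}\le e^{C\kappa(w-v)}$.

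*Proof.* Given $\Pi$, a uniformly random union $S$ of components has $\mathbb E\,v(S)=v(\Pi)/2$. By Jensen's inequality, $e^{v(\Pi)/2}$ is at most the sum of $e^{v(S)}$ over all unions of components. Hence
$$\mathbb E\,e^{v(\Pi)/2}\le\sum_{S\subseteq V}e^{v(S)-w(S)}=\mathbb E_{w-v}\,2^{|\Pi|}.$$
Apply Theorem 7(ii). ∎

## 5. Truncating inclusion–exclusion

Put $\mu(\pi)=(-1)^{|\pi|-1}(|\pi|-1)!$. The sum of $\mu(\pi)$ over all coarsenings $\pi$ of $\Pi$ is $\mathbf 1_{K=0}$. Taking expectations gives the classical formula
$$R=\sum_\pi\mu(\pi)e^{-w(\pi)}.\tag{4}$$

The factorials are too large for a term-by-term estimate. We preserve their cancellations by truncating with a smooth cutoff, constructed as in [Hör83, §1.3].

Choose powers of two $a_j=\Theta(1/(j\ln^2(j+1)))$ with $\sum_{j\ge1}a_j\le1/2$. Let $\psi$ be the convolution of $\mathbf 1_{(-\infty,1/2]}$ with the uniform densities on $[0,a_1],\dots,[0,a_{n+1}]$. Then $\psi\in C^n$, $\psi=1$ on $[0,1/2]$, and $\psi=0$ on $[1,\infty)$. Moreover,
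$$\|\psi^{(j)}\|_\infty\le\prod_{i\le j}\frac2{a_i}\le\big(Cj\ln^2(j+1)\big)^j\qquad(1\le j\le n).$$
The function $\psi$ is piecewise polynomial on a grid of polynomial size, so it can be computed in polynomial time.

For nonnegative edge costs $c$ and $k>0$, define
$$R_{c,k}=\sum_\pi\mu(\pi)\,e^{-w(\pi)}\,\psi(c(\pi)/k).$$

**Lemma 9.** $|R-R_{c,k}|\le e^{C\kappa^2}\,\mathbb P(c(\Pi)>k/2)^{1/2}$.

*Proof.* Rescale so that $k=1$. We have $R_{c,1}=\mathbb E\,I(\Pi)$, where $I(\Pi)=\sum\mu(\pi)\psi(c(\pi))$ and the sum runs over the coarsenings of $\Pi$. If $c(\Pi)\le1/2$, then $I(\Pi)=\mathbf 1_{K=0}$.

Now fix $\Pi$ with $K\ge1$. On $G/\Pi$, contract each edge at rate $tc_e$ during the time interval $[0,1]$. We compute in two ways the probability of ending with one vertex. By (4) it is $\sum\mu(\pi)e^{-tc(\pi)}$. Summing instead over the sequence of contracted edges, with intermediate partitions $\pi_0=\Pi,\pi_1,\dots$ and with $s_0=0$, it is
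$$\sum_{e_1,\dots,e_K}\prod_{i}(tc_{e_i})\int_{0<s_1<\dots<s_K<1}\exp\Big(-t\sum_i(s_i-s_{i-1})\,c(\pi_{i-1})\Big)\,ds.$$
(This is a form of the tree formula of [BK87].) Thus
$$\sum\mu(\pi)e^{-tc(\pi)}=t^K\int e^{-tx}\,d\nu(x)\le1\qquad(t>0),$$
where $\nu$ is a positive, compactly supported measure on $[0,\infty)$ that does not depend on $t$.

Taking $t=K$ gives $\nu([0,1])\le(e/K)^K$. The functions $e^{-tx}$ span a dense subspace of $C^K$ on any compact interval, so $I(\Pi)=(-1)^K\int\psi^{(K)}\,d\nu$. Therefore
$$|I(\Pi)|\le\big(C\ln^2(K+1)\big)^K.$$

On the event $K=j\ge1$ we thus have $I^2\le e^{jt_j}$, with $t_j=C+4\ln\ln(j+2)$. By Theorem 7(ii),
$$\mathbb E[I^2\mathbf 1_{K=j}]\le e^{-2j}\,\mathbb E\,e^{(t_j+2)K}\le e^{C\kappa\sqrt j-2j}\le e^{C\kappa^2-j}.$$
Sum over $j$, and apply Cauchy–Schwarz to $\mathbb E[\,|I|\,\mathbf 1_{c(\Pi)>1/2}]$. ∎

## 6. Preparing the graph

Write $L=\ln(1/\varepsilon)$ and $\Lambda=(\ln en)^{0.985}$. A cut of small weight may contain many edges of tiny weight. We first eliminate such edges.

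**Lemma 10.** Suppose $R(G)\ge\varepsilon$. In deterministic time polynomial in the input size and $1/\varepsilon$, one can construct a connected multigraph $G'$ on $V$ such that:

- all edges have the same weight $w_0$, a power of $1/2$ with $1/w_0\le(\ln(en)/\varepsilon)^{O(1)}$;
- $|R(G')-R(G)|\le\varepsilon/2$ and $\kappa(G')\le CL$.

*Proof.* Merge parallel edges, cap the weights at $\ln(4n^2/\varepsilon)$, and round them to multiples of $\varepsilon/(4n^2)$. This changes $R$ by at most $\varepsilon/4$. Since $R\le1-e^{-w(S)}$ for every cut $S$, all cuts now have weight at least $\lambda=\varepsilon/2$. Also $\kappa\le CL$ by Theorem 7(i).

*A cut approximation.* Given $\eta\le1/2$, we construct weights $w'$ with $|w'(S)-w(S)|\le\eta w(S)$ for all $S$.

Apply (C) to the weights, scaled to integers. For $e=uv$, define a vector $b_e$, indexed by the pieces $P\ne V$, by $b_e(P)=\mathbf 1_P(u)-\mathbf 1_P(v)$. Then $\|b_e\|^2\le2h$. Put
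$$A=\sum_ew_eb_eb_e^{\mathsf T}+(\lambda/\alpha)I.$$
Given $S$, take the labelling from (C), and let $y(P)$ be the label of $P$ minus the label of its parent. Then $b_e\cdot y=\mathbf 1_S(u)-\mathbf 1_S(v)$ and $\|y\|^2\le\alpha w(S)/\lambda$. Hence $y^{\mathsf T}Ay\le2w(S)$. Writing $g_e=A^{-1/2}b_e$, it therefore suffices to achieve
$$\Big\|\sum_e(w_e'-w_e)\,g_eg_e^{\mathsf T}\Big\|\le\eta/2.$$

We use the derandomized matrix sampling of [WX08]. Make $T=\lceil\|w\|/w_0\rceil$ trials. Each trial adds a copy of edge $e$ with weight $w_0$, with probability $w_e/(Tw_0)$, and adds nothing with the remaining probability. Let $Y$ be the matrix $w_0g_eg_e^{\mathsf T}$ contributed by one trial (or zero), minus its mean. With $\rho=2h\alpha w_0/\lambda$, we have $\|Y\|\le\rho$ and $\mathbb EY^2\preceq(\rho/T)I$. So $\mathbb Ee^{\pm tY}\preceq e^{t^2\rho/T}I$ whenever $t\rho\le1$.

Let $X$ be the running sum of the matrices $Y$. By the Golden–Thompson inequality, each trial has an outcome that multiplies $\operatorname{tr}e^{tX}+\operatorname{tr}e^{-tX}$ by at most $e^{t^2\rho/T}$. Choose such an outcome each time. There are at most $2n$ pieces, so at the end $\|X\|\le\ln(4n)/t+t\rho$. Take $t=\sqrt{\ln(4n)/\rho}$, and let $w_0$ be the largest power of $1/2$ for which $\rho\le\eta^2/(16\ln4n)$. Then $\|X\|\le\eta/2$.

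*The effect on $R$.* Let $w_\theta=w+\theta(w'-w)$ for $\theta\in[0,1]$. Every partition satisfies $|w'(\pi)-w(\pi)|\le2\eta\,w_\theta(\pi)$. By (1) and Theorem 4, both $|d\kappa/d\theta|$ and $|dR/d\theta|$ are at most $C\eta\ln^2(en)\,\kappa(w_\theta)$. Take $\eta$ to be a sufficiently small constant times $\varepsilon/(L\ln^2en)$. Then $\kappa$ at most doubles along the path, and $R$ changes by at most $\varepsilon/4$. ∎

Next we choose the costs. They are a variant of the inverse edge strengths of [BK15].

**Lemma 11.** On $G'$ one can compute, in polynomial time, costs $c$ and an even integer $M\le2\Lambda/w_0$ such that every $Mc_e$ is a positive integer at most $M$, every cut has cost at least $1$, and
$$\mathbb P(c(\Pi)>k/2)\le\exp\big(C\kappa-k/(36\Lambda)\big)\qquad\text{for all }k>0.$$

*Proof.* Here $w$, $\Pi$ and $\kappa$ refer to $G'$. Let $J$ be least with $2^J\ge\Lambda$, and put $M=2^J/w_0$.

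Start from $\mathcal P_{-1}=\{V\}$. For $j=0,\dots,J$, obtain $\mathcal P_j$ from $\mathcal P_{j-1}$ by splitting a part along a cut of weight less than $2^j$ in its induced subgraph, for as long as this is possible. Then $w(\mathcal P_j)\le2^j|\mathcal P_j|$. So (2) gives
$$|\mathcal P_j|\le\kappa\exp(2^{j+1}).$$

Let $E_j$ be the set of edges that lie inside a part of $\mathcal P_j$ and, if $j<J$, join different parts of $\mathcal P_{j+1}$. Give each edge of $E_j$ cost $2^{-j}w_0$. Among the edges between parts of $\mathcal P_0$, give cost $1$ to those of one spanning tree of $G'/\mathcal P_0$, and cost $w_0$ to the rest. The edges between parts of $\mathcal P_0$ have total cost at most $2|\mathcal P_0|\le2e^2\kappa$.

A cut that splits no part of $\mathcal P_0$ contains an edge of cost $1$. For any other cut, take the largest $j$ such that it splits a part of $\mathcal P_j$. Its edges inside that part belong to $E_j$ and have weight at least $2^j$. So every cut has cost at least $1$.

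For $j<J$, put $\lambda=2^{j+1}$ and $v_j=\lambda^{-2}w\mathbf 1_{E_j}$. Since $d(e)\le1$, deleting $E_j$ increases $\kappa$ by at most the weight of $E_j$. That weight is at most $\lambda e^{2\lambda}\kappa$. Hence $\kappa(w-w\mathbf 1_{E_j})\le e^{3\lambda}\kappa$, and Lemma 3 gives $\kappa(w-v_j)\le e^3\kappa$. For $v_J=w/\Lambda^2$, Theorem 4 gives $\kappa(w-v_J)\le C\kappa$.

By Corollary 8, $\mathbb E\,e^{v_j(\Pi)/2}\le e^{C\kappa}$ for every $j\le J$. Moreover,
$$c(\Pi)\le2e^2\kappa+\sum_{j<J}2^{j+2}v_j(\Pi)+\Lambda\,v_J(\Pi),$$
and the coefficients of the $v_j$ sum to at most $9\Lambda$. By convexity, $\mathbb E\exp(c(\Pi)/(18\Lambda))\le e^{C\kappa}$. Apply Markov's inequality. ∎

## 7. Summing over cheap partitions

There may be $n^{\Omega(k)}$ partitions of cost at most $k$, so we cannot list them. We combine a tree packing with a decomposition along small cuts, as Lokshtanov, Saurabh and Surianarayanan [LSS20] did for finding a minimum $k$-cut. To count exactly, we add a truncated recursion for ratios, in the style of [Wei06, PR17].

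**Proposition 12.** Let a multigraph have positive integer edge lengths $\ell$, and suppose every cut has length at least $M$, where $M\ge2$ is even. For a colouring $\chi:V\to[q]$, let $m(\chi)=\prod xz^{\ell_e}$, with the product over bichromatic edges and with formal variables $x,z$. For any integer $k\ge1$, the polynomial
$$\sum_\chi m(\chi)\bmod z^{kM+1}$$
can be computed deterministically in time $\mathrm{poly}(n,\|\ell\|)\,(qkM\ln en)^{O(k)}$.

*Proof.* All arithmetic is modulo $z^{kM+1}$, and "degree" means degree in $z$. Call $\chi$ *feasible* if $m(\chi)$ has degree at most $kM$.

**Step 1: boundary patterns.** By (B), find $M/2$ spanning trees that together use each edge $e$ at most $\ell_e$ times. For each tree, take a closed tour that traverses each of its edges twice. A colouring of degree at most $jM$ has at most $2j$ bichromatic edges in some tree. So it changes colour at most $4j$ times on some tour.

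For $X\subseteq V$, let $\mathcal L(X)$ be the set of colourings of $X$ that change colour at most $4k$ times when $X$ is listed in order of first visit on some tour. This list has at most $M(q(|X|+1))^{4k+1}$ members. It contains the restriction of every feasible colouring.

**Step 2: light pieces.** Apply (C) to $\ell$, and put $b=\lceil2\alpha kM\rceil$. Call a piece $P$ *light* if $\ell(P)\le b$; in particular $V$ is light. For a light piece $P$:

- its *children* are the maximal light pieces properly contained in $P$;
- its *core* is the set of its vertices that lie in no child;
- $\partial P$ is the set of its vertices incident with an edge leaving $P$, so $|\partial P|\le b$.

Given a colouring and a *background* colour $a$, call a child *active* if it is not coloured entirely $a$.

*For feasible $\chi$ and light $P$, there is a colour $a$ such that the core has colour $a$ and at most $b$ children are active.*

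To see this, apply (C) to each colour class, and mark every piece that is labelled differently from its parent for some class. The marked pieces have total boundary length at most $2\alpha kM$. So they are light, and there are at most $b$ of them.

In the decomposition tree, the path between two differently coloured vertices uses the edge above some marked piece. Hence all vertices of $P$ whose paths up to $P$ avoid these edges have the same colour. These vertices include the core and every child that contains no marked piece. This proves the assertion.

**Step 3: clusters of active children.** Fix a light piece $P$. Call two children *adjacent* if an edge joins them or if both meet $\partial P$. Each child has at most $2b$ neighbours.

Restrict each tour to $P$ by deleting the entries outside $P$. A *trace* is the set of children met by a contiguous arc of a restricted tour, provided that the arc avoids the core and meets at most $b$ children. Consecutive entries of a restricted tour are joined by an edge or both lie in $\partial P$. So traces are connected.

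A given child $Q$ lies in only $b^{O(1)}$ traces. Indeed, the arc of a trace other than $\{Q\}$ contains a step into or out of $Q$, and each tour has at most $2b$ such steps. The trace is determined by this step and by the numbers of distinct children that the arc meets on its two sides.

Let $\mathcal A_j$ be the family of connected sets of at most $b$ children that are unions of at most $2j$ traces. Starting from any one of its traces, such a set can be built by repeatedly adding a trace that meets or is adjacent to the current union. So at most $b^{O(j)}$ members of $\mathcal A_j$ contain a given child, and they can be listed in time $\mathrm{poly}(n)\,b^{O(j)}$.

We use the following fact.

$(*)$ *Suppose a colouring of $V$ has degree at most $jM$, with $j\ge1$, gives the core colour $a$, and has at most $b$ active children. Then every connected component of the set of active children belongs to $\mathcal A_j$.*

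Indeed, on some restricted tour the entries not coloured $a$ form at most $2j$ arcs. The active set is the union of their traces.

**Step 4: the tables.** We process the light pieces from the bottom up. For each $P$ we define a set $\mathcal F_P$ of colourings of $P$ that contains the restriction of every feasible colouring. For $\tau\in\mathcal L(\partial P)$ we compute
$$Z_P(\tau)=\sum_{\chi\in\mathcal F_P,\ \chi|_{\partial P}=\tau}m_P(\chi),$$
where $m_P$ involves only the edges inside $P$. Colourings with other boundary patterns are discarded. The single entry of the table for $V$ is the required polynomial.

Suppose first that the core is empty and that $P$ has at most $2(k+1)b$ children. Enumerate $\mathcal L(\bigcup_Q\partial Q)$, where $Q$ ranges over the children. For each pattern, multiply the children's table entries and the factors of the edges between children. Summing these products according to the pattern on $\partial P$ gives the table. Here $\mathcal F_P$ is the set of colourings so counted.

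In the remaining case, call the members of $\mathcal A_k$ *clusters*. Fix a background $a$. For a cluster $\Gamma$ and a pattern $\tau\in\mathcal L(\bigcup_{Q\in\Gamma}\partial Q)$, put
$$\omega(\Gamma,\tau)=E(\Gamma,\tau)\prod_{Q\in\Gamma}\Big(Z_Q(\tau|_{\partial Q})-\mathbf 1[\tau\equiv a\text{ on }\partial Q]\Big).$$
Here $E(\Gamma,\tau)$ is the product of the factors of the edges inside $P$ that leave some child in $\Gamma$, with all vertices outside $\Gamma$ coloured $a$. The subtraction removes the all-$a$ colouring of $Q$. So $\omega(\Gamma,\tau)$ counts colourings whose active set is exactly $\Gamma$.

Let $\mathcal F_P$ consist of the colourings formed as follows. Choose a background $a$ and a family of pairwise disjoint, nonadjacent clusters. On each cluster choose a colouring counted by some $\omega(\Gamma,\tau)$. Colour everything else $a$. The monomials of the clusters multiply. By Step 2 and $(*)$, the set $\mathcal F_P$ contains the restriction of every feasible colouring.

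At most one of the chosen clusters meets $\partial P$. Call the clusters that avoid $\partial P$ *inner*, and put $\omega_\Gamma=\sum_\tau\omega(\Gamma,\tau)$. A colouring of an inner cluster extends by $a$ to a nonconstant colouring of $V$ with the same monomial. This has two consequences for an inner cluster $\Gamma$:

- every term of $\omega_\Gamma$ has degree at least $M$;
- by $(*)$, if $\omega_\Gamma$ has a term of degree at most $jM$, then $\Gamma\in\mathcal A_j$.

So a term of degree at most $kM$ uses at most $k+1$ clusters and has at most $(k+1)b$ active children. Its background is therefore determined by the colouring: it is the colour of the core, or of a strict majority of the children. Its clusters are then the components of the active set. Thus no colouring is counted twice.

**Step 5: summing over inner clusters.** For a set $A$ of children avoiding $\partial P$, let $Y(A)$ be the sum of $\prod\omega_\Gamma$ over all families of disjoint, nonadjacent clusters inside $A$.

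To compute the table, enumerate $a$ and the cluster meeting $\partial P$, if there is one, together with its pattern. These determine the colouring of $\partial P$. Multiply the cluster's weight by $Y(A)$, where $A$ consists of the children that avoid $\partial P$ and are neither in nor adjacent to that cluster.

It remains to compute $Y(A)$. It is a telescoping product of at most $n$ ratios $\varrho(A',Q)=Y(A')/Y(A'\setminus\{Q\})$, each a power series in $z$ with constant term $1$. Writing $N[\Gamma]$ for $\Gamma$ together with its neighbours,
$$\varrho(A,Q)=1+\sum_{Q\in\Gamma\subseteq A}\omega_\Gamma\,\frac{Y(A\setminus N[\Gamma])}{Y(A\setminus\{Q\})}.$$
The last quotient is a product of at most $3b^2$ reciprocals of ratios $\varrho$.

Suppose we need $\varrho(A,Q)$ modulo $z^{jM}$. At most $b^{O(i)}$ clusters containing $Q$ have lowest degree in $[iM,(i+1)M)$, and only $i\ge1$ occurs. For these clusters, the recursive ratios are needed only modulo $z^{(j-i)M}$. The number of recursive calls therefore satisfies
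$$t(j)\le1+\sum_{i=1}^{j-1}b^{O(i)}\,t(j-i),$$
which gives $t(k+1)=b^{O(k)}$.

There are at most $2n$ pieces. Each has at most $nb^{O(k)}$ clusters, and each pattern list has size $(qb)^{O(k)}$. All coefficients have polynomial bit length. This gives the stated running time. ∎

## 8. Proof of Theorem 1

We may assume that the edges of positive weight connect $G$. Let $\lambda$ be the minimum cut weight, so that $U\ge e^{-\lambda}$.

**Additive error under the promise $R\ge\varepsilon$.** Construct $G'$, $c$ and $M$ by Lemmas 10 and 11. Put $k=\lceil C\Lambda L^2\rceil$ with $C$ sufficiently large. Since $\kappa(G')=O(L)$, Lemmas 9 and 11 show that $R_{c,k}(G')$ is within $\varepsilon/2$ of $R(G')$. So it is within $\varepsilon$ of $R(G)$.

To compute it, apply Proposition 12 with $\ell=Mc$. Grouping colourings by their partitions into colour classes gives
$$\sum_\chi m(\chi)=\sum_\pi q(q-1)\cdots(q-|\pi|+1)\,m(\pi).$$
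The coefficient of $q$ is $\sum_\pi\mu(\pi)m(\pi)$. A partition of cost at most $k$ has at most $2k$ parts. So, modulo $z^{kM+1}$, this coefficient can be interpolated from the values at $q=0,1,\dots,2k$. Now set $x=e^{-w_0}$ and replace each $z^i$ by $\psi(i/(kM))$. The result is $R_{c,k}(G')$.

Apart from polynomial factors, the running time is
$$(kM\ln en)^{O(k)}=\exp\big(O(\Lambda L^2(L+\ln\ln en))\big)\le\exp\big(O(L^3\log^{0.99}n)\big).$$

**Removing the promise.** If $\lambda<\varepsilon$, then $R<\varepsilon$ and we output $0$. Otherwise, a union bound over cuts gives $R(tw)\ge1/2$ at $t=n/\varepsilon$.

Decrease $t$ to $1$ in steps of at most $\varepsilon/\|w\|$, running the algorithm above at each step. By (1), each step changes $R$ by at most $\varepsilon$. As long as the estimate is at least $3\varepsilon$, the promise holds at the next step. If an estimate falls below $3\varepsilon$, then $R(w)<4\varepsilon$ and we output $0$.

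This gives additive error $4\varepsilon$ on every input, with polynomially many calls.

**Very reliable networks.** Suppose $e^{-\lambda}\le(\varepsilon/n)^{20}$. Following [Kar99], output the sum of the failure probabilities of the at most $n^4$ cuts of weight at most $2\lambda$.

By (A), the heavier cuts contribute at most $2n^6e^{-2\lambda}$. The union of two distinct cuts has weight at least $3\lambda/2$, because their symmetric difference is a cut. So by Bonferroni's inequality, the overcount is at most $n^8e^{-3\lambda/2}$. Both bounds are at most $\varepsilon e^{-\lambda}\le\varepsilon U$.

From now on we may assume $U\ge(\varepsilon/n)^{20}$.

**Part (a).** For $m=1,2,4,\dots$, run the additive algorithm on $G^{(m)}$ to obtain $r_m\in[0,1]$ with $|r_m-R^m|\le\varepsilon/100$. Stop at the first $m$ with $r_m\le1/2$, and output $1-r_m^{1/m}$.

If $m=1$, then $U\ge0.49$ and the output is accurate. Otherwise $R^{m/2}\ge0.49$, so $R^m\in[0.24,0.51]$. Then $-\frac1m\ln r_m$ approximates $-\ln R$ to relative error $\varepsilon$. The map $x\mapsto1-e^{-x}$ is increasing and concave and vanishes at $0$, so it does not increase relative error.

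We stop with $m=O(1/U)$. Hence all the graphs used have $(n/\varepsilon)^{O(1)}$ vertices, which gives the first time bound. The second follows from $aX^{0.99}\le X+a^{100}$, with $X=\ln(n/\varepsilon)$.

**Part (b).** We may assume $n^{-\beta}\le1/2$, since otherwise $n$ is bounded and (4) can be evaluated directly.

For the analysis, put $m=\lceil1/U\rceil$ and $\delta=(\beta/(1+\beta))^2$. Since $R^m\ge1/8$, Theorem 7(i) gives $\kappa(G^{(m)})\le C$. Applying Lemma 3 to $G^{(m)}$ and using $n\le m^{1/\beta}$,
$$1+m\big(\kappa((1-\delta)w)-1\big)\le C(mn)^{\sqrt\delta}\le Cm.$$
So $\kappa(w)\le\kappa((1-\delta)w)\le C$. Corollary 8 and Lemma 9, with $c=w$, now give
$$|R-R_{w,k}|\le Ce^{-\delta k/8}.$$
This is at most $\varepsilon(\varepsilon/n)^{20}\le\varepsilon U$ for some $k=O_\beta(\log(n/\varepsilon))$.

In a partition of weight at most $k$, the boundary weights of the parts sum to at most $2k$. By (A), all such partitions can be listed in time $s^{O(1)}n^{O(k/\lambda)}$. Since $\lambda\ge\beta\ln n$, this is $(s/\varepsilon)^{O_\beta(1)}$. Output $1-R_{w,k}$. ∎
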